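# Santaló inequality for log terminal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Gorenstein toric singularity, the Blaschke–Santaló inequality bounds the product of the normalized volume and the number of torus fixed points on a crepant resolution. We prove that such a bound holds without a torus action. For every klt singularity and every log canonical complement, the normalized volume times the volume of the skeleton is at most an explicit constant depending only on the dimension. We also prove a Santaló inequality for every polarized log Calabi–Yau pair. The fixed points have to be replaced by zero-dimensional strata: the corresponding bound for the Euler number fails in dimension five.

## 0. Introduction

All varieties are complex and all divisors have rational coefficients. Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$, and let $A$ be the log discrepancy with respect to this pair. The normalized volume of the singularity [Li] is
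$$\widehat{\mathrm{vol}}(x,X,\Delta)=\inf_v\ A(v)^n\,\mathrm{vol}(v),$$
where $v$ runs over the valuations centred at $x$.

He, Seong and Yau [HSY] proposed to bound the volume of a toric Calabi–Yau cone by invariants of a crepant resolution. Moraga and Süß [MS] deduced such a bound from the Blaschke–Santaló inequality. For a Gorenstein toric singularity, the product of $\widehat{\mathrm{vol}}$ and the volume of the defining polytope is bounded in each dimension. That volume counts the torus fixed points on a crepant resolution $Y$, when one exists, and so equals $\chi(Y)$.

As far as we know, it has remained open whether a bound of this kind holds for singularities which are not toric. The normalized volume is known to control the local fundamental group [XZ1] and the minimal log discrepancy (see [Han]). There are also boundedness theorems [LMS], [XZ2], which give no rate.

In this paper we solve this problem. Let $D\ge 0$ be a $\mathbb Q$-Cartier divisor such that $(X,\Delta+D)$ is log canonical. On a log resolution, call a point $y$ a *corner* if it lies on $n$ divisors $E_{y,1},\dots,E_{y,n}$ with log discrepancy zero for $(X,\Delta+D)$. Put
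$$Z_x=\sum_{y\ \text{corner over}\ x}\ \frac1{A(E_{y,1})\cdots A(E_{y,n})}.$$
This number does not depend on the resolution, and in the Gorenstein toric case it is the volume of the polytope. A monomial valuation at $y$ shows at once that each single term is at most $n^n/\widehat{\mathrm{vol}}$. We prove that the whole sum obeys a bound of the same shape (Theorem 3.1):
$$\widehat{\mathrm{vol}}(x,X,\Delta)\cdot Z_x\le C_n .$$
In particular, a crepant semistable resolution has at most $C_n/\widehat{\mathrm{vol}}$ points over $x$ at which $n$ components meet. The dependence on the volume is optimal, and $Z_x$ cannot be replaced by $\chi(Y)$ (Section 4). We first treat the projective analogue (Theorem 1.7). It extends the Santaló inequality, up to a dimensional factor, from polytopes to all polarized log Calabi–Yau pairs.

The proofs use bases adapted to all log canonical places at once. In the projective case these were constructed by Blum and Liu [BL], and Y. Li [LiY] applied such bases to the metric SYZ conjecture. We choose $n$ basis elements at random and compare the degree of the resulting map with the Jacobian of its tropicalization. The local case also needs an $L^2$ estimate of the type used for the openness conjecture in [Be], [GZ].

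## 1. The Santaló inequality for log Calabi–Yau pairs

**Definition 1.1.** Let $(X,\Gamma)$ be an $n$-dimensional lc pair with $\Gamma\geq 0$. For a projective birational morphism $\pi:Y\to X$, write $K_Y+\Gamma_Y=\pi^*(K_X+\Gamma)$. We call $\pi$ a *log resolution* if $Y$ is smooth and $\Gamma_Y$ has simple normal crossing support. When a decomposition $\Gamma=\Delta+D$ is given, we require this of the union of the supports of $\Gamma_Y$ and $\pi^*D$.

A *corner* is a point $y\in Y$ lying on $n$ components $E_{y,i}=\{z_i=0\}$ of coefficient one in $\Gamma_Y$. Let $\sigma_y\simeq\mathbb R^n_{>0}$ be the set of monomial valuations at $y$ with weights $w_i=v(z_i)>0$. Put
$$S=\bigsqcup_y\sigma_y .$$
This is the top-dimensional open part of the skeleton of $(X,\Gamma)$. We give it the Lebesgue measure $dv=dw_1\cdots dw_n$, and write $|G|$ for the measure of a set $G$.

A point $v\in\sigma_y$ is *generic* if its weights are linearly independent over $\mathbb Q$. Almost every point is generic. For generic $v$ and a rational function $f\neq0$, define the exponent $\nu_v(f)\in\mathbb Z^n$ by $v(f)=\langle w,\nu_v(f)\rangle$. The function $v\mapsto v(f)$ is piecewise linear on $\sigma_y$, with gradient $\nu_v(f)$ at generic points. If $\nu_v(f)=\nu_v(g)$, then $v(f-cg)>v(f)$ for some $c\in\mathbb C$.

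**1.2.** The generic points of $S$ are exactly the lc places of $(X,\Gamma)$ of rational rank $n$ (see [JM], [BL, §2.2]). Near such a point $v$, the weights on two log resolutions are related by a matrix in $GL_n(\mathbb Z)$, because both sets of weights are bases of the value group of $v$. So $(S,dv)$ is independent of $Y$ up to null sets.

**Definition 1.3.** Suppose that $\Gamma=\Delta+D$, where $(X,\Delta)$ is klt and $\Delta,D\ge0$. Then $A=A_{X,\Delta}$ is linear and positive on each $\sigma_y$, and $A(v)=v(D)$ on $S$. Define
$$Z=\int_Se^{-A(v)}\,dv=n!\,\bigl|\{v\in S: A(v)\le1\}\bigr|=\sum_y\frac1{A(E_{y,1})\cdots A(E_{y,n})}.$$
For a closed point $x\in X$, define $S_x$ and $Z_x$ in the same way, using only the corners over $x$.

Let $\omega_n$ be the volume of the unit ball in $\mathbb R^n$, and put
$$c_n=\omega_n^2\,(n+2)^n .$$

**Lemma 1.4.** *Let $\Lambda_m\subset\mathbb Z^n$ be contained in a ball of radius $O(m)$ about the origin, and suppose that $\#\Lambda_m/m^n\to\beta$. Then*
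$$\liminf_{m\to\infty}\ m^{-n(n+2)}\sum_{\xi_1,\dots,\xi_n\in\Lambda_m}\det(\xi_1,\dots,\xi_n)^2\ \ge\ \frac{n!\,\beta^{n+2}}{c_n}.$$

*Proof.* For a bounded measurable set $K\subset\mathbb R^n$, put $M(K)=\int_K\xi\xi^{T}d\xi$. We use the classical inequality $\det M(K)\ge|K|^{n+2}/c_n$. To see it, apply an element of $SL_n(\mathbb R)$ to make $M(K)$ scalar. Among sets of given volume, the trace $\int_K|\xi|^2$ is least for a ball centred at the origin, and for that ball equality holds.

Take $K_m=\Lambda_m+[-\frac12,\frac12]^n$ and $M_m=\sum_{\xi\in\Lambda_m}\xi\xi^T$. Then
$$M(K_m)=M_m+\tfrac1{12}\,\#\Lambda_m\cdot \mathrm{Id}.$$
The matrices $M_m/m^{n+2}$ are bounded and the last term is $O(m^n)$. Hence $\liminf m^{-n(n+2)}\det M_m\ge\beta^{n+2}/c_n$. By the Cauchy–Binet formula, the sum in the statement equals $n!\det M_m$. $\square$

The next lemma is an integrated form of the fundamental inequality of valuation theory. It is close to the tropical multiplicity formula of Sturmfels and Tevelev [ST].

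**Lemma 1.5.** *Let $F_1,\dots,F_n$ be nonzero rational functions on $X$. Put*
$$t(v)=(v(F_1),\dots,v(F_n)),\qquad J(v)=|\det(\nu_v(F_1),\dots,\nu_v(F_n))|.$$
*Let $G\subset S$ be a measurable set of generic points with $t(G)\subset[0,m]^n$. Assume one of the following:*

*(a) the $F_j$ are algebraically dependent, or $[\mathbb C(X):\mathbb C(F_1,\dots,F_n)]\le d$;*

*(b) $G\subset S_x$, the $F_j$ lie in the maximal ideal of $R=\mathcal O_{X,x}$, and $R/(F_1,\dots,F_n)$ has length at most $d$.*

*Then $\int_GJ^2\,dv\le d\,m^n$.*

*Proof.* The map $t$ is piecewise linear with Jacobian $J$, so
$$\int_GJ^2\,dv=\int_{[0,m]^n}\ \sum_{v\in G,\ t(v)=\tau}J(v)\ d\tau .$$
It is enough to bound the inner sum by $d$. Suppose that $t(v)=\tau$ and $J(v)\ne0$. Then $\tau_1,\dots,\tau_n$ are linearly independent over $\mathbb Q$, and they generate a subgroup of index $J(v)$ in the value group of $v$.

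In case (a) it follows that the $F_j$ are algebraically independent. Moreover $v$ extends the monomial valuation of $\mathbb C(F_1,\dots,F_n)$ with weights $\tau$, and its ramification index is $J(v)$. The ramification indices of the distinct extensions of a valuation add up to at most the degree of the field extension [ZS, VI.11]. This gives the bound.

In case (b) the completion $\widehat R$ is a domain. It is a finite extension of $\mathbb C[[F_1,\dots,F_n]]$, generated as a module by at most $d$ elements. Each $v\in\sigma_y$ extends to $\widehat R$ through $\widehat R\to\mathbb C[[z_1,\dots,z_n]]$, which is injective by Izumi's theorem [Re]. Its restriction to $\mathbb C[[F_1,\dots,F_n]]$ is the monomial valuation with weights $\tau$. The same argument applies to the fraction fields of these two rings. $\square$

We quote the following result.

**Proposition 1.6** ([BL, Theorem 1.2]). *Let $(X,\Gamma)$ be a projective lc pair with $K_X+\Gamma\sim_{\mathbb Q}0$, and let $H$ be an ample line bundle. Then $H^0(X,H)$ has a basis $\theta_1,\dots,\theta_N$ such that*
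$$v\Bigl(\sum a_i\theta_i\Bigr)=\min\{v(\theta_i):a_i\ne0\}$$
*for all $a_i\in\mathbb C$ and all lc places $v$ of $(X,\Gamma)$.*

For an ample $\mathbb Q$-Cartier divisor $L$, let $T_L(v)$ be the supremum of $v(s)/m$ over all nonzero $s\in H^0(X,mL)$ with $mL$ Cartier.

**Theorem 1.7.** *Let $(X,\Gamma)$ be an $n$-dimensional projective lc pair with $K_X+\Gamma\sim_{\mathbb Q}0$, and let $L$ be an ample $\mathbb Q$-Cartier divisor. Put $P_L=\{v\in S:T_L(v)\le1\}$. Then*
$$\frac{L^n}{n!}\cdot|P_L|\ \le\ c_n .$$

*Proof.* Let $m$ be such that $mL$ is very ample. Take a basis $\theta_1,\dots,\theta_{N_m}$ of $H^0(X,mL)$ as in 1.6, and a section $s_0$ which does not vanish at the image of any corner. For generic $v\in P_L$, put
$$\Lambda_m(v)=\{\nu_v(\theta_i/s_0):1\le i\le N_m\}.$$
By 1.6 and the last sentence of 1.1, these $N_m$ exponents are distinct. They have nonnegative entries and satisfy $\langle w,\xi\rangle\le m$. So Lemma 1.4 applies with $\beta=L^n/n!$.

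For each tuple $(i_1,\dots,i_n)$, the functions $F_j=\theta_{i_j}/s_0$ satisfy (a) of 1.5 with $d=m^nL^n$. We sum the inequality of 1.5 over all $N_m^n$ tuples:
$$\int_{P_L}\ \sum_{\xi_1,\dots,\xi_n\in\Lambda_m(v)}\det(\xi_1,\dots,\xi_n)^2\,dv\ \le\ N_m^n\cdot m^nL^n\cdot m^n .$$
Divide by $m^{n(n+2)}$ and let $m\to\infty$. Fatou's lemma and 1.4 give
$$|P_L|\cdot\frac{n!\,\beta^{n+2}}{c_n}\le\beta^n\cdot n!\,\beta ,$$
which is the assertion. $\square$

**Corollary 1.8.** *Let $(X,\Delta)$ be a projective klt pair with $L=-(K_X+\Delta)$ ample, and let $\alpha=\inf A/T_L$ be its alpha invariant. Let $D\sim_{\mathbb Q}L$ be effective with $(X,\Delta+D)$ lc. Then*
$$\alpha^n\,L^n\cdot Z\le(n!)^2c_n .$$
*If $(X,\Delta)$ is K-semistable, then $L^n\cdot Z\le(n+1)^n(n!)^2c_n$.*

*Proof.* The set $\{v\in S:A(v)\le\alpha\}$ lies in $P_L$ and has measure $\alpha^nZ/n!$. For a K-semistable pair one has $\alpha\ge1/(n+1)$ by [FO], [BlJ]. $\square$

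## 2. Ideals and Valuations

**2.1.** This section provides a local substitute for Proposition 1.6. Let $(X,\Delta)$ be klt and $(X,\Gamma=\Delta+D)$ lc as in 1.3, and let $x$ be a closed point with $S_x\ne\emptyset$. We shrink $X$ around $x$ freely. Write $(R,\mathfrak m)=\mathcal O_{X,x}$; this ring is Cohen–Macaulay. For $v\in S_x$ put $\mathfrak a_s(v)=\{f\in R:v(f)\ge s\}$. We denote length by $\ell$ and multiplicity by $e$. The following facts are standard.

(i) Any two valuations in $S_x$ are bounded on $R$ by constant multiples of each other and of the $\mathfrak m$-adic order. The same holds for divisorial valuations centred at $x$ ([Re]).

(ii) One has $\mathrm{vol}(v)=\lim n!\,\ell(R/\mathfrak a_s(v))/s^n=\lim e(\mathfrak a_s(v))/s^n$ ([Cu]).

(iii) The function $\mathrm{vol}$ is continuous on each $\sigma_y$, since $v\ge cv'$ implies $\mathrm{vol}(v)\le c^{-n}\mathrm{vol}(v')$.

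A point of $S_x$ with rational weights is a multiple of $\mathrm{ord}_E$, where $E$ is a divisorial lc place of $(X,\Gamma)$ centred at $x$.

**2.2.** Fix such lc places $E_1,\dots,E_k$. For $u\in\mathbb Z_{\ge0}^k$ put
$$\mathfrak a(u)=\{f\in R:\mathrm{ord}_{E_i}f\ge u_i\ \text{for all }i\},$$
and let $e_1,\dots,e_k$ be the standard basis of $\mathbb Z^k$. The proof of the next lemma is based on the criterion of Mehta and Ramanathan [MR], by which a corner produces a Frobenius splitting.

**Lemma 2.3.** *For $I\subset\{1,\dots,k\}$ and $j\notin I$,*
$$\mathfrak a(u+e_j)\cap\sum_{i\in I}\mathfrak a(u+e_i)=\sum_{i\in I}\mathfrak a(u+e_i+e_j).$$

*Proof.* The inclusion $\supset$ is clear. Take a log resolution $Y$ on which all the $E_i$ appear, and a corner $y\in Y$ over $x$. Choose an integer $N>0$ and a rational $N$-canonical form $\sigma$ with $\mathrm{div}_X\sigma=-N\Gamma$. Then $\mathrm{div}_Y\sigma=-N\Gamma_Y$.

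Only finitely many ideals occur in the statement, each of the form $\pi_*\mathcal O_Y(-\sum u_i'E_i)$. Spread out all the data over a finitely generated $\mathbb Z$-algebra. Over a dense open subset of its spectrum, these ideals and their sums and intersections have flat quotients and commute with base change. So it is enough to prove the equality on one geometric fibre over this open set. We take a fibre of characteristic $p\equiv1\pmod N$ and keep the notation.

The rational section $\sigma^{-(p-1)/N}$ of $\omega^{1-p}$ defines an additive map $\Phi$ of the function field with $\Phi(f^pf')=f\,\Phi(f')$; see [BK, §1.3]. If the section is $g\cdot(dz_1\wedge\dots\wedge dz_n)^{1-p}$ in local coordinates at a smooth point of any model, then $\Phi(f)=\mathrm{Tr}(gf)$. Here $\mathrm{Tr}$ is $p^{-1}$-linear. It sends $\prod z_i^{a_i}$ to $\prod z_i^{(a_i-p+1)/p}$ if these exponents are integers, and to $0$ otherwise.

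Along a prime divisor $E$ with coefficient $\gamma$ in the crepant boundary, $g$ has order $(p-1)\gamma$. Hence
$$\mathrm{ord}_E\,\Phi(f)\ \ge\ \frac{\mathrm{ord}_Ef+(p-1)(\gamma-1)}p .$$
For divisors on $X$ we have $\gamma\ge0$, so the right side exceeds $-1$ when $f$ is regular. Thus $\Phi(R)\subset R$ by normality. For the $E_l$ we have $\gamma=1$, so $\mathrm{ord}_{E_l}\Phi(f)\ge\frac1p\mathrm{ord}_{E_l}f$. At $y$, the function $g$ is a unit times $(z_1\cdots z_n)^{p-1}$. So $\Phi(1)$ does not vanish at $y$, and it is a unit of $R$.

Now let $f=\sum_{i\in I}f_i$ lie in $\mathfrak a(u+e_j)$, with $f_i\in\mathfrak a(u+e_i)$. Then
$$\Phi(1)\,f=\Phi(f^p)=\sum_{i\in I}\Phi(f_if^{p-1}).$$
The order of $f_if^{p-1}$ along $E_l$ is at least $pu_l$ for every $l$, and is greater than $pu_l$ for $l=i,j$. Therefore $\Phi(f_if^{p-1})\in\mathfrak a(u+e_i+e_j)$. $\square$

**Lemma 2.4.** *There is a family $\Theta$ of elements of $R$ such that, for each $l=1,\dots,k$, the initial forms of its members are a basis of the graded ring $\mathrm{gr}_{E_l}R$.*

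*Proof.* Put $Q_I(u)=\mathfrak a(u)/\sum_{i\in I}\mathfrak a(u+e_i)$, and write $Q(u)$ when $I=\{1,\dots,k\}$. By 2.3, for $j\notin I$ there is an exact sequence
$$0\to Q_I(u+e_j)\to Q_I(u)\to Q_{I\cup\{j\}}(u)\to0 .$$
If $I\neq\emptyset$ and the other entries of $u$ are fixed, then $Q_I(u)=0$ for $u_j\gg0$, by 2.1 (i).

For every $u$, choose elements of $\mathfrak a(u)$ lifting a basis of $Q(u)$, and let $\Theta$ consist of all of them. The degree $a$ part of $\mathrm{gr}_{E_l}R$ is $Q_{\{l\}}(ae_l)$. Apply the exact sequence to the indices $j\ne l$ one after another. This gives a finite filtration of $Q_{\{l\}}(ae_l)$ whose graded pieces are the $Q(u)$ with $u_l=a$. So the members of $\Theta$ with $u_l=a$ map to a basis of this space. $\square$

**Proposition 2.5.** *Let $v_0\in S_x$ have rational weights, and let $\mathfrak c=\mathfrak a_m(v_0)$ with $m>0$. There are $\theta_1,\dots,\theta_N\in R$, where $N=\ell(R/\mathfrak c)$, with the following property. For every generic $v\in S_x$ and every $s\le v(\mathfrak c)$, the exponents $\nu_v(\theta_i)$ with $v(\theta_i)<s$ are distinct, and their number is $\ell(R/\mathfrak a_s(v))$.*

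*Proof.* For $v\in S_x$, the function $\bar v(f)=\min\{v(f),v(\mathfrak c)\}$ is well defined on $R/\mathfrak c$. Call a basis $(\theta_i)$ of $R/\mathfrak c$ *adapted to $v$* if
$$\bar v\Bigl(\sum a_i\theta_i\Bigr)=\min\{\bar v(\theta_i):a_i\ne0\}$$
for every nonzero vector $(a_i)$. This means that each of the finitely many subspaces $\{\bar v\ge s\}$ contains at least as many basis vectors as its dimension. So the bases adapted to $v$ form a Zariski closed subset of the variety of all bases.

Given finitely many rational points of $S_x$, apply 2.4 to them together with $v_0$. The members of $\Theta$ with $v_0<m$ give a basis of $R/\mathfrak c$ adapted to all these points. Since the variety of bases is Noetherian, one basis is adapted to every rational point of $S_x$. It is then adapted to every point of $S_x$, because $v\mapsto\bar v(f)$ is continuous.

Lift this basis to $R$, and let $v$ be generic. The exponents in question are distinct by the last sentence of 1.1. Their number is the codimension of $\{\bar v\ge s\}=\mathfrak a_s(v)/\mathfrak c$. $\square$

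## 3. The bound for the normalized volume

**Theorem 3.1.** *Let $x$ be a closed point of an $n$-dimensional klt pair $(X,\Delta)$. Let $D\geq0$ be a $\mathbb Q$-Cartier divisor such that $(X,\Delta+D)$ is lc. Then*
$$\widehat{\mathrm{vol}}(x,X,\Delta)\cdot Z_x\ \le\ C_n,\qquad C_n=(n!)^2\,c_n\,(1200\,n)^{n(n+1)}.$$

**3.2. The setting.** We may assume that $S_x\ne\emptyset$. Put
$$V=\inf_{v\in S_x}A(v)^n\mathrm{vol}(v)\ \ge\ \widehat{\mathrm{vol}}(x,X,\Delta)>0 .$$
We shall prove that $VZ_x\le C_n$. Fix $\delta>0$. By 2.1 (iii) there is a point $v_0\in S_x$ with rational weights such that
$$A(v_0)=1,\qquad V_0:=\mathrm{vol}(v_0)\le(1+\delta)V .$$
Put $\mathfrak c_m=\mathfrak a_m(v_0)$, and define functions on $S_x$ by
$$\varphi_m(v)=\frac{v(\mathfrak c_m)}m,\qquad\varphi=\lim_m\varphi_m=\inf_m\varphi_m,\qquad\rho=\frac\varphi A .$$
The limit exists by subadditivity and is positive by 2.1 (i). The function $\rho$ is homogeneous of degree zero.

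Claim 3.3 bounds the measure of the part of $S_x$ where $\rho$ is not small. Claim 3.5 shows that this part is a definite fraction of the whole.

**Claim 3.3.**
$$V\int_{\{\varphi\le1\}}\rho^{\,n(n+2)}\,dv\ \le\ (1+\delta)^{n+1}\,n!\,c_n .$$

*Proof.* Take $\theta_1,\dots,\theta_{N_m}$ as in 2.5 for the ideal $\mathfrak c_m$. For generic $v\in S_x$ put
$$\Lambda_m(v)=\{\nu_v(\theta_i):v(\theta_i)<m\varphi(v)\}.$$
Since $m\varphi(v)\le v(\mathfrak c_m)$, Proposition 2.5 shows that Lemma 1.4 applies with
$$\beta=\frac{\mathrm{vol}(v)\,\varphi(v)^n}{n!}\ \ge\ \frac{V\rho(v)^n}{n!}.$$

Fix a tuple $(i_1,\dots,i_n)$. Let $G$ be the set of generic $v$ with $\varphi(v)\le1$ and $v(\theta_{i_j})<m\varphi(v)$ for all $j$. We show that
$$\int_G\det\bigl(\nu_v(\theta_{i_1}),\dots,\nu_v(\theta_{i_n})\bigr)^2dv\ \le\ e(\mathfrak c_m)\,m^n. \tag{3.3.1}$$
If some $\theta_{i_j}$ is a unit, the determinant vanishes. Otherwise let $g_1,\dots,g_n$ generate a reduction of $\mathfrak c_m$. As $R$ is Cohen–Macaulay, $R/(g_1,\dots,g_n)$ has length $d=e(\mathfrak c_m)$. Put $F_j=g_j+c\,\theta_{i_j}$ for a general $c\in\mathbb C^*$.

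By semicontinuity, $R/((F_1,\dots,F_n)+\mathfrak m^{d+1})$ has length at most $d$. By Nakayama's lemma, so does $R/(F_1,\dots,F_n)$. For $v\in G$ we have $v(\theta_{i_j})<v(g_j)$, so $\nu_v(F_j)=\nu_v(\theta_{i_j})$ and $v(F_j)<m$. Now (3.3.1) follows from 1.5 (b).

Summing (3.3.1) over all tuples, we obtain
$$\int_{\{\varphi\le1\}}\ \sum_{\xi_1,\dots,\xi_n\in\Lambda_m(v)}\det(\xi_1,\dots,\xi_n)^2\,dv\ \le\ N_m^n\,e(\mathfrak c_m)\,m^n .$$
Divide by $m^{n(n+2)}$ and let $m\to\infty$. By Fatou's lemma, 1.4 and 2.1 (ii),
$$\frac{n!}{c_n}\int_{\{\varphi\le1\}}\Bigl(\frac{V\rho^n}{n!}\Bigr)^{n+2}dv\ \le\ \Bigl(\frac{V_0}{n!}\Bigr)^nV_0 .$$
The claim follows from $V_0\le(1+\delta)V$. $\square$

For the next two claims we fix a particular log resolution. Take a dlt modification $X'\to X$ of $(X,\Gamma)$. Let $Y\to X'$ be a log resolution which is an isomorphism over the generic point of every lc centre and extracts no lc place (see [Ko]). The corners of $Y$ are then the zero-dimensional lc centres of $X'$.

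Assume that $X$ is affine. Choose $N>0$, a rational $N$-canonical form $\sigma$ and a regular function $h$ with $\mathrm{div}\,\sigma=-N\Gamma$ and $\mathrm{div}\,h=ND$. At a corner $y$ we have
$$\sigma=r_y\Bigl(\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}\Bigr)^{N},$$
where $r_y$ is a unit.

**Claim 3.4.** *The number $|r_y(y)|$ is the same for all corners $y$ over $x$.*

*Proof.* We use Kollár's theorem [Ko, Theorem 4.40]: the lc centres of $X'$ which are minimal among those whose image contains $x$ are $\mathbb P^1$-linked. Here it says that any two corners over $x$ are joined by a chain of lc centres $C\simeq\mathbb P^1$, where the different on each $C$ is the sum of two corners. The residue of $\sigma$ on such a curve is a constant multiple of $(dz/z)^N$. So its residues at the two corners agree up to sign. $\square$

We rescale $\sigma$ so that this number is $1$.

**Claim 3.5.**
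$$\int_{\{\varphi\ge1\}}e^{-A}\,dv\ \ge\ \frac{Z_x}{1200}.$$

*Proof.* It is enough to prove the inequality with $\varphi_m$ in place of $\varphi$ for each $m$. Indeed, $\varphi_m\to\varphi$ pointwise, and the reverse Fatou lemma applies to the finite measure $e^{-A}dv$.

Let $g_1,\dots,g_s$ be regular functions which generate $\mathfrak c_m$ and have $x$ as their only common zero. Put
$$\psi=\frac1m\log\sum|g_j|^2 .$$
Let $\Omega$ be the intersection of $X$ with a small ball about $x$ in an affine embedding. We assume that $\psi<0$ on $\Omega$, and that all corners over $\overline\Omega$ lie over $x$. Normalize the Lebesgue measure $\lambda$ so that the unit disc has area $1$. For $0<\varepsilon\le1$, consider the measure
$$\mu_\varepsilon=|h|^{2\varepsilon/N}\,|\sigma|^{2/N}$$
on $\Omega$.

*Step 1: the limit $\varepsilon\to0$.* This computation is of the kind made in [BoJ]. In normal crossing coordinates on $Y$, with $E_i=\{z_i=0\}$, the measure $\mu_\varepsilon$ is
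$$\prod_i|z_i|^{2(b_i+\varepsilon a_i)-2}\,d\lambda,\qquad b_i=A_{X,\Gamma}(E_i),\quad a_i=\mathrm{ord}_{E_i}D,$$
times a positive factor bounded uniformly in $\varepsilon$. If $b_i=0$, then $a_i=A(E_i)>0$. So the mass outside fixed polydiscs around the corners is $O(\varepsilon^{1-n})$.

On a small polydisc around a corner, the positive factor is as close to $1$ as we wish for small $\varepsilon$, by 3.4. Substitute $z_i=\exp(-w_i/2\varepsilon+\sqrt{-1}\,\vartheta_i)$. Then
$$\varepsilon^n\prod_i|z_i|^{2\varepsilon a_i-2}\,d\lambda=e^{-A(w)}\,dw\,d\vartheta,$$
where $d\vartheta$ is the probability Haar measure on the torus. For generic $w$, a single monomial of each $g_j$ dominates as $\varepsilon\to0$, so $\varepsilon\psi\to-\varphi_m(w)$. By the reverse Fatou lemma,
$$\limsup_{\varepsilon\to0}\ \varepsilon^n\mu_\varepsilon\{\varepsilon\psi<-1\}\ \le\ \int_{\{\varphi_m\ge1\}}e^{-A}\,dv. \tag{3.5.1}$$

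Next let $F_\varepsilon$ be any holomorphic functions on $\Omega$ with $F_\varepsilon(x)=1$. In each of our polydiscs, the average of $|F_\varepsilon|^2$ over $\vartheta$ is at least $1$. Hence
$$\liminf_{\varepsilon\to0}\ \varepsilon^n\int_\Omega|F_\varepsilon|^2\,d\mu_\varepsilon\ \ge\ Z_x. \tag{3.5.2}$$

*Step 2: the construction of $F_\varepsilon$.* We use Hörmander's estimate in the following form (see [De, VIII.6]). Let $U$ be a Stein manifold with a nowhere vanishing holomorphic $n$-form $\eta$, and let $\Psi$ be a smooth plurisubharmonic function on $U$. Let $\gamma$ be a smooth $\bar\partial$-closed $(0,1)$-form such that
$$\sqrt{-1}\,\bar\gamma\wedge\gamma\le H\sqrt{-1}\,\partial\bar\partial\Psi$$
for a function $H\ge0$. Then $\bar\partial u=\gamma$ has a solution with
$$\int_U|u|^2e^{-\Psi}|\eta|^2\le\int_UHe^{-\Psi}|\eta|^2,$$
provided that the right side is finite.

Let $U$ be the complement in $\Omega$ of a principal divisor containing $x$, $\mathrm{Sing}\,X$ and $\mathrm{Supp}\,\Gamma$, chosen so that such a form $\eta$ exists. On $U$ we have $\mu_\varepsilon=e^{-\Psi_0}|\eta|^2$ with $\Psi_0$ pluriharmonic. Take a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,-3]$, $\chi=0$ on $[-1,\infty)$ and $|\chi'|\le1$. Put
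$$\gamma=\bar\partial\,\chi(\varepsilon\psi),\qquad\Psi=\Psi_0+\varepsilon\psi+e^{\varepsilon\psi}.$$
Since $\sqrt{-1}\,\partial\bar\partial\Psi\ge e^{\varepsilon\psi}\sqrt{-1}\,\partial(\varepsilon\psi)\wedge\bar\partial(\varepsilon\psi)$, we may take $H=\chi'(\varepsilon\psi)^2e^{-\varepsilon\psi}$. As $0<e^{\varepsilon\psi}<1$, the solution $u$ satisfies
$$\int_U|u|^2d\mu_\varepsilon\ \le\ \int_U|u|^2e^{-\varepsilon\psi}d\mu_\varepsilon\ \le\ e^7\,\mu_\varepsilon\{\varepsilon\psi<-1\}. \tag{3.5.3}$$
So $F_\varepsilon=\chi(\varepsilon\psi)-u$ is holomorphic on $U$. Since $(1+e^{7/2})^2<1200$, it satisfies
$$\int_U|F_\varepsilon|^2d\mu_\varepsilon\ \le\ 1200\,\mu_\varepsilon\{\varepsilon\psi<-1\}. \tag{3.5.4}$$

The divisor $\Gamma-\varepsilon D$ is effective, so the density of $\mu_\varepsilon$ is locally bounded below on the smooth locus of $\Omega$. Hence $F_\varepsilon$ is locally square integrable there and extends holomorphically to the smooth locus. By normality it extends to $\Omega$.

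Near $x$ we have $F_\varepsilon-1=-u$. If $F_\varepsilon(x)\ne1$, then (3.5.3) shows that $e^{-\varepsilon\psi}$ is $\mu_\varepsilon$-integrable near $x$. This is impossible, because the log discrepancy of $(X,\Gamma-\varepsilon D,\mathfrak c_m^{\varepsilon/m})$ at the divisorial valuation $v_0$ is
$$\varepsilon A(v_0)-\varepsilon\varphi_m(v_0)\le0 .$$
Therefore $F_\varepsilon(x)=1$. Now (3.5.1), (3.5.2) and (3.5.4) give the claim. $\square$

**3.6.** We can now finish the proof of Theorem 3.1. For a nonnegative function $g$ on $S_x$ which is homogeneous of degree zero, write
$$\langle g\rangle=Z_x^{-1}\int_{S_x}g\,e^{-A}dv .$$
This is an average with respect to a probability measure. Integration along rays gives
$$\int_{S_x}\varphi\,e^{-A}dv=n\,Z_x\,\langle\rho\rangle,\qquad\int_{\{\varphi\le1\}}\rho^{\,n(n+2)}dv=\frac{Z_x}{n!}\,\langle\rho^{\,n(n+1)}\rangle .$$
The first identity and Claim 3.5 yield $\langle\rho\rangle\ge1/(1200\,n)$. By Jensen's inequality,
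$$\langle\rho^{\,n(n+1)}\rangle\ge(1200\,n)^{-n(n+1)}.$$
The second identity and Claim 3.3 now give $VZ_x\le(1+\delta)^{n+1}C_n$. Letting $\delta\to0$ proves the theorem. $\square$

**Corollary 3.7.** *In the situation of 3.1, take any log resolution. The number of corners over $x$ whose $n$ divisors all satisfy $A\le1$ is at most $C_n/\widehat{\mathrm{vol}}(x,X,\Delta)$.*

*In particular, let $\pi:Y\to X$ be a projective crepant resolution, and let $t$ be a function on $X$ whose divisor on $Y$ is reduced with simple normal crossings. Then this divisor has at most $C_n/\widehat{\mathrm{vol}}(x,X)$ points of multiplicity $n$ over $x$.*

*Proof.* Each such corner contributes at least $1$ to $Z_x$. For the second assertion take $\Delta=0$ and $D=\mathrm{div}\,t$. $\square$

**Corollary 3.8.** *Let $f\ne0$ be a regular function on a smooth $n$-fold vanishing at $x$. Let $c$ be its log canonical threshold at $x$, and let $Z_{\mathrm{top}}(s)$ be its local topological zeta function. Then*
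$$\lim_{s\to-c}\Bigl(1+\frac sc\Bigr)^nZ_{\mathrm{top}}(s)\ \le\ \frac{C_n}{n^n}.$$

*Proof.* On a log resolution of $f$, with open strata $E_I^\circ$, one has
$$Z_{\mathrm{top}}(s)=\sum_I\chi(E_I^\circ\cap\pi^{-1}(x))\prod_{i\in I}\frac1{A(E_i)+s\,\mathrm{ord}_{E_i}f}.$$
So the limit is $Z_x$ for $\Delta=0$ and $D=c\,\mathrm{div}f$. A smooth point has normalized volume $n^n$. $\square$

**3.9.** A skeleton can have arbitrarily many cones, and in general it has no linear structure to which convex geometry could be applied. The adapted basis takes the place of the monomials. A random $n$-tuple from it has a large Jacobian on every cone, while the degree of the tuple limits how often the images of the cones can overlap.

The constants obtained in this way are surely far from optimal. The theorem says nothing when there is no corner over $x$, and it does not count crepant divisors which are not lc places of $(X,\Delta+D)$.

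## 4. Examples

**Example 4.1.** Let $(X,L)$ be the polarized toric variety of a polytope $Q$, with toric boundary $\Gamma$. Then $T_L(v)$ is the width of $Q$ in the direction $v$. So $P_L$ is the polar body of $Q-Q$ up to a null set, and Theorem 1.7 reads
$$|Q|\cdot|(Q-Q)^\circ|\le c_n .$$
The classical Santaló and Brunn–Minkowski inequalities give this with the constant $\omega_n^2/2^n$.

For a local example, let $X=\{x_1\cdots x_n=t^k\}$ and $D=\mathrm{div}\,t$. This is the quotient of $\mathbb C^n$ by a diagonal subgroup of $SL_n$ of order $k^{n-1}$. At the origin $Z_x=k^{n-1}$, and $\widehat{\mathrm{vol}}=n^n/k^{n-1}$ by the finite degree formula [XZ1]. So the dependence on the volume in Theorem 3.1 cannot be improved.

**Example 4.2.** For $n\ge3$ and $d\ge2$, let
$$X_d=\{x_1x_2=z_1^d+\dots+z_{n-1}^d\},\qquad D=\mathrm{div}(z_1\cdots z_{n-1}),$$
and let $x$ be the origin. The functions $x_1,z_1,\dots,z_{n-1}$ identify $X_d$ birationally with a torus, and the invariant volume form of this torus has divisor $-D$ on $X_d$. So $(X_d,D)$ is lc. Up to a null set, $S_x$ consists of the monomial valuations with
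$$a_i=v(z_i)>0,\qquad0<v(x_1)<d\min_ia_i .$$
Hence
$$Z_x=\int d\,\min_i(a_i)\,e^{-\sum a_i}\,da=\frac d{n-1}.$$

This is a Brieskorn singularity with exponents $(2,2,d,\dots,d)$. By [LST], such a cone is K-semistable if the sum of the inverse exponents lies in $(1,1+n/d]$. Here the sum is $1+(n-1)/d$. So the weights $(d/2,d/2,1,\dots,1)$ compute the normalized volume [LX], and
$$\widehat{\mathrm{vol}}(x,X_d)=\frac{4(n-1)^n}d .$$
The product $\widehat{\mathrm{vol}}\cdot Z_x=4(n-1)^{n-1}$ is independent of $d$. Thus Theorem 3.1 has the right order also for singularities which are not toric.

**Example 4.3.** In 4.2 take $n=5$ and $d=4m$. Let $X$ be the quotient of $X_d$ by $\mu_4$, acting by scalars on $z_1,\dots,z_4$. By the finite degree formula,
$$\widehat{\mathrm{vol}}(x,X)=256/m .$$

Let $B$ be the total space of $\mathcal O_{\mathbb P^3}(-4)$, which is a crepant resolution of $\mathbb C^4/\mu_4$. On $B$, the function $f=\sum z_i^d$ has divisor $mE+G$. Here $E$ is the zero section and $G$ is the part of $B$ over the Fermat surface of degree $d$. The variety $\{x_1x_2=f\}\subset B\times\mathbb C^2$ is a crepant modification of $X$. Near $E\cap G$ it has the equation $x_1x_2=s^mu$, where $E=\{s=0\}$ and $G=\{u=0\}$.

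The blow-up of $\{x_1=s=0\}$ is crepant. One of its two charts is smooth, and the other has the same equation with $m$ lowered by one. After $m$ such steps we obtain a projective crepant resolution $Y\to X$.

The fibre of $Y\to B$ has Euler number $0$ outside $E\cup G$. It has Euler number $m$ over $E\setminus G$, $1$ over $G\setminus E$, and $m+1$ over $E\cap G$. Therefore
$$\chi(Y)=m\,\chi(E)+\chi(G)=4m+d(d^2-4d+6).$$
So $\widehat{\mathrm{vol}}(x,X)\cdot\chi(Y)$ grows like $m^2$. The toric inequality, stated in terms of the Euler number, does not extend to all Gorenstein canonical singularities.
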